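\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introapplication}{Application}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
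\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}

\title[Unicity of types]{Types on maximal compact subgroups by reduction to depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We ask which irreducible representations of a maximal compact subgroup
of a tame $p$-adic group determine a single Bernstein block. For a
supercuspidal block, the conjecture of unicity of types predicts that
they are all induced from Yu's type. We disprove this conjecture. For
every $p\geq5$, split $G_2$ has a supercuspidal representation of depth
$2/3$ with a type on a maximal compact subgroup that is not induced
from any Yu type.

We also prove unicity, for large residue fields, in two ranges. The
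first consists of all blocks, supercuspidal or not, whose initial
twisted Levi subgroup has full unramified rank. It includes all
depth-zero blocks and the principal series of split groups. The second
consists of the supercuspidal blocks whose smallest positive depth is
at least $8$; here the depth-zero part of the type may be defined on
any group between a parahoric subgroup and the full stabilizer. The
proofs cancel the positive-depth part of the type and then use traces
on finite groups.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Fix a nonarchimedean local field $F$, with residue field $\ff$ of order
$q$ and characteristic $p$, and a connected reductive $F$-group $G$. An
irreducible smooth representation $\tau$ of a compact open subgroup
$K\subset G(F)$ is \emph{typical} for a Bernstein block $\fs$ if every
irreducible representation of $G(F)$ containing $\tau$ belongs to
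$\fs$. For a supercuspidal block this says that $(K,\tau)$ is a type
\cite{BK}. By induction, a known type gives typical representations of
every larger compact subgroup. For an inertial form of the local
Langlands correspondence one needs the converse, a list of all typical
representations of a maximal compact subgroup.

Let $\pi$ be a supercuspidal representation from Yu's construction
\cite{Yu}, with type $(J,\lambda)$. The conjecture of unicity of types,
in the form given by Latham and Nevins \cite{LN19,LN21}, predicts that
each type $(K,\tau)$ for $\pi$ on a maximal compact subgroup satisfies,
after conjugation,
\begin{equation}\label{eq:unicity}
 J\subset K,\qquad \tau\simeq\Ind_J^K\lambda .
\end{equation}
We study this question by reducing it to depth zero. The reduction
proves unicity in a wide range. It also isolates a layer of $J$ on
which the conjecture could fail, and we show that it does fail there.

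\begin{introapplication}[Theorem~\ref{thm:G2}]
Let $p\geq5$ and let $G$ be split of type $G_2$. There are a Yu
supercuspidal representation $\pi$ of depth $2/3$, a maximal compact
subgroup $K$ and an irreducible representation $\tau$ of $K$ such that
$\pi\simeq\cind_K^{G(F)}\tau$, while $\tau$ is not induced from any Yu
type for $\pi$. The conjecture of unicity of types is therefore false.
\end{introapplication}

Henniart classified the typical representations for $\GL_2$
\cite{Hen}, and Pa\v sk\=unas proved unicity for supercuspidal
representations of $\GL_n$ \cite{Pas}. Latham treated the depth-zero
supercuspidal representations of general groups \cite{Lat17} and
supercuspidal representations of special linear groups \cite{Lat18}.
Latham--Nevins showed that a toral supercuspidal representation can
have several conjugacy classes of types on maximal compact subgroups.
Their examples satisfy \eqref{eq:unicity}, and they proved
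\eqref{eq:unicity} for toral representations of simply connected groups
under a depth condition \cite{LN19}. For general Yu data they gave two
sufficient conditions for a Mackey component to contain no type
\cite{LN21}. Among the results for other blocks are those of Nadimpalli
for depth-zero blocks of $\GL_n$ \cite{Nad}, and of Mondal--Nadimpalli
for depth-zero blocks of split classical groups \cite{MN}.

\subsection*{The reduction}
Assume that $G$ splits over a tame extension, that $p\geq5$, and that
$p$ does not divide the order of the absolute Weyl group $W$. Each
block then has a Kim--Yu type \cite{KY,Fin-types}. It is built from a
tower of twisted Levi subgroups $G^0\subset\cdots\subset G^d=G$,
characters $\phi_i$ of depths $r_i$, a point $x$ in the building of
$G^0$, and a cuspidal representation $\sigma$ of $G^0_x/G^0_{x,0+}$.
For each point $z$ in the building of $G^0$, the tower and the
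characters give a pro-$p$ group $N_z$, a compact group $J_z=G^0_zN_z$
and a Heisenberg--Weil representation $\kappa_z$ of $J_z$. The type is
$(J,\lambda)=(J_x,\sigma\otimes\kappa_x)$. Put $J^\circ=G^0_{x,0}N_x$.
We call the datum \emph{relatively unramified} if $G^0$ and $G$ have
the same split rank over the maximal unramified extension of $F$. This
holds for depth-zero blocks, for the principal series of split groups,
and whenever $G^0$ splits over an unramified extension.

We take the general idea of reducing to depth zero from Mishra's comparison of representations and
Langlands parameters \cite{Mis}, which builds on the Hecke algebra
reduction of Adler--Fintzen--Mishra--Ohara \cite{AFMO}. Here we move every
conjugating or intertwining element into $G^0$, cancel the factor
coming from the characters $\phi_i$, and decide what remains by
nonvanishing of traces on a finite group. Typical representations are
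not considered in \cite{Mis}. An equivalence of blocks does not record
restriction to $K$, so we carry out the cancellation on the compact
groups themselves.

\subsection*{Comparison with the tame types}
Every maximal compact subgroup is the stabilizer $G_y$ of a point of
the enlarged building. We treat all such stabilizers.

\begin{theorem}[Reduction of typical representations]\label{thm:main}
Keep the hypotheses above, and suppose that $q\geq q_0$, for a constant
$q_0$ depending only on $\dim G$. Let $\tau$ be an $\fs$-typical
representation of $K=G_y$. After conjugating $(y,\tau)$, the following
hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If the datum is relatively unramified, then $y$ lies in the
building of $G^0$ and
\[
 \tau\simeq\Ind_{J_y}^K(\rho\otimes\kappa_y)
\]
for an irreducible representation $\rho$ of $G^0_y/G^0_{y,0+}$.
Moreover $\tau$ contains a Kim--Yu type for $\fs$ defined on a subgroup
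of $K$. If $\fs$ is supercuspidal, then $K=G_x$ and
\eqref{eq:unicity} holds.
\item If $\fs$ is supercuspidal, $G^0\neq G$ and $r_0\geq8$, then
$J^\circ\subset K$ and
\[
 \tau\simeq\Ind_{J\cap K}^K(\sigma_0\otimes\kappa_x)
\]
for an irreducible constituent $\sigma_0$ of $\sigma|_{G^0_x\cap K}$.
In particular \eqref{eq:unicity} holds when $G^0_x=G^0_{x,0}$.
\end{enumerate}
\end{theorem}

An irreducible representation of $K$ containing a type for $\fs$ is
typical. Thus (a) says that the typical representations of $K$ are
exactly the constituents of the representations induced from conjugates
of Kim--Yu types for $\fs$. In (b) the pair
$(J\cap K,\sigma_0\otimes\kappa_x)$ is again a Yu type, provided that
one allows any group between $G^0_{x,0}$ and $G^0_x$ at depth zero, as
in \cite{KY}. In the $G_2$ example $J=J^\circ$. It therefore refutes
this weaker form of the conjecture as well, and it shows that a depth
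hypothesis is needed in (b).

\begin{remark}[Scope]
The counterexample requires only $p\geq5$. The positive results require
$q\geq q_0$, and we do not compute $q_0$. We do not claim that $8$ is
optimal. For data which are not relatively unramified, we do not
classify the typical representations when $r_0<8$ or when the block is
not supercuspidal.
\end{remark}

\subsection*{Outline of the proofs}
If $\tau$ is typical and meets $\sigma\otimes\kappa_x$ on $J\cap K$,
then every perturbation of $\sigma$ which is invisible on $J\cap K$
still occurs in the block. This test goes back to \cite{Hen,Pas} and is
the method of \cite{LN19,LN21}. After cancelling $\kappa_x$, we obtain
an induced representation of a finite reductive group with boundedly
many constituents. Its trace is nonzero at a very regular element, by a
counting argument of the kind used in \cite{CO}. So $K$ contains such
an element. This determines $y$ for relatively unramified
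supercuspidal data. For ramified data, perturbations of positive depth
bound the distance from $x$ to $y$ by an absolute constant. A sum over
unipotent elements then shows that $K$ contains the parahoric subgroup
of $G^0$. Other blocks are reached through Jacquet modules and a trace
identity from the theory of coprime actions.

The bound on the distance says nothing about a Heisenberg layer of very
small depth. In the last section we find a vertex whose stabilizer
meets this layer in a hyperplane. A hyperplane contains a polarization,
and Howe's method of inducing from a polarization \cite{Howe} produces
the new type.

\section{Typicality and finite trace tests}\label{sec:tests}
We write $G$ also for $G(F)$. Representations are smooth and complex.
For a finite set $\fS$ of Bernstein blocks, call $(K,\tau)$
\emph{$\fS$-typical} if every irreducible representation containing
$\tau$ belongs to a block in $\fS$. A finitely generated nonzero
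representation has an irreducible quotient. Hence this condition is
equivalent to $\cind_K^G\tau$ lying in the sum of the blocks in $\fS$.

\begin{lemma}[The perturbation test]\label{lem:test}
Let $(K,\tau)$ be $\fS$-typical, and let $\Lambda$ be an irreducible
representation of a compact open subgroup $H$. If
$\Hom_{H\cap K}(\tau,\Lambda)\ne0$, then $\Lambda$ occurs in an
irreducible representation belonging to $\fS$.
\end{lemma}
\begin{proof}
Mackey theory gives a nonzero map $\cind_K^G\tau\to\cind_H^G\Lambda$.
So the $\fS$-component of the target is nonzero. It is finitely
generated, and each of its irreducible quotients contains $\Lambda$.
\end{proof}

The next statement is the uncertainty principle for finite abelian
groups \cite{DS}.

\begin{lemma}[Few characters]\label{lem:few}
A nonzero linear combination $f$ of at most $m$ characters of a finite
abelian group $A$ is nonzero on at least $|A|/m$ elements.
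\end{lemma}
\begin{proof}
Write $f=\sum c_\chi\chi$. By Cauchy--Schwarz and Parseval,
\[
 \max|f|^2\leq m\sum|c_\chi|^2=\frac m{|A|}\sum_{a\in A}|f(a)|^2
 \leq\frac{m\,|\operatorname{supp}f|}{|A|}\max|f|^2. \qedhere
\]
\end{proof}

For a character $\theta$ of a group $Q$, write $V^{Q,\theta}$ for the
$\theta$-isotypic subspace of $V$. The following identity is familiar
from the Glauberman correspondence.

\begin{lemma}[Coprime traces]\label{lem:coprime}
Let $a$ have finite order prime to $p$ and normalize a pro-$p$ group
$Q$ and a smooth character $\theta$ of $Q$. Let $Q^a$ be the
centralizer of $a$ in $Q$. For a finite-dimensional smooth
representation $V$ of $\langle a\rangle\ltimes Q$,
\[
 \tr(a\mid V^{Q,\theta})=\tr(a\mid V^{Q^a,\theta}).
\]
\end{lemma}
\begin{proof}
By coprimality, taking fixed points of $a$ commutes with passing to
quotients of $Q$. So we may assume that $Q$ is finite. The
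prime-to-$p$ part of any element of $aQ$ is $Q$-conjugate to $a$.
Therefore the map $Q\times Q^a\to aQ$, $(n,m)\mapsto n\,am\,n^{-1}$, is
surjective, with fibres of order $|Q^a|$. The function
$an\mapsto\theta(n)^{-1}\tr(an\mid V)$ is invariant under conjugation
by $Q$. Its averages over $aQ$ and $aQ^a$ are thus equal, and these
averages are the two traces.
\end{proof}

Let $\sG$ be a connected reductive $\ff$-group with absolute Weyl group
$W_\sG$. A maximal torus is \emph{elliptic} if it lies in no proper
parabolic $\ff$-subgroup. An element of a maximal torus is
\emph{regular} if that torus is its connected centralizer. A possibly
reducible representation of $\sG(\ff)$ is \emph{cuspidal} if all its
constituents are.

\begin{lemma}[Subgroups with cuspidal induction]\label{lem:finite}
Let $\sigma_1$ be a nonzero representation of a subgroup
$\Gamma\subset\sG(\ff)$. Suppose that
$X=\Ind_\Gamma^{\sG(\ff)}\sigma_1$ is cuspidal, with at most $b$
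distinct irreducible constituents.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item There are an elliptic maximal torus $\sS$ and a subset
$\Omega\subset\sS(\ff)$, with
$|\Omega|\geq|\sS(\ff)|/(b|W_\sG|)$, such that every regular element of
$\Omega$ is conjugate to an element of $\Gamma$.
\item Suppose $p\nmid|W_\sG|$. If a closed $\ff$-subgroup $\sH$
contains $\Gamma$ and an elliptic maximal torus, then $\sH=\sG$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi$ be the character of $X$.

(a) The regular character is a linear combination of Deligne--Lusztig
characters \cite[7.5]{DL}. As $\chi(1)\ne0$, some
$\langle\chi,R_\sS^\vartheta\rangle$ is nonzero. Since $\chi$ is
cuspidal, $\sS$ is elliptic. Put
$f=\sum_\vartheta\langle\chi,R_\sS^\vartheta\rangle\,\vartheta$, a
function on $\sS(\ff)$. It equals $\chi$ on regular elements
\cite[7.6]{DL}. The characters $\vartheta$ contributed by one
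irreducible constituent are geometrically conjugate \cite[6.3]{DL}, so
$f$ has at most $b|W_\sG|$ terms. Take for $\Omega$ the support of $f$
and apply Lemma~\ref{lem:few}. An induced character vanishes off the
conjugates of the inducing subgroup.

(b) The group $\sH^\circ$ is reductive. Otherwise the Borel--Tits
theorem \cite{BT} would put $\sH$ in a proper parabolic
$\ff$-subgroup. The component group of $\sH$ is a subquotient of
$W_\sG$, so all unipotent elements of $\sH$ lie in $\sH^\circ$. Put
$\rho=\Ind_\Gamma^{\sH(\ff)}\sigma_1$. A proper parabolic
$\ff$-subgroup of $\sH^\circ$ is defined by an $\ff$-cocharacter. Its
unipotent radical is thus $\sH\cap\sV$, for the unipotent radical $\sV$
of a proper parabolic $\ff$-subgroup of $\sG$. If $\rho$ had invariants
under $(\sH\cap\sV)(\ff)$, then $X$ would have invariants under
$\sV(\ff)$. Hence $\rho$ is cuspidal on $\sH^\circ(\ff)$.

Alvis--Curtis duality is self-adjoint, acts on cuspidal characters by a
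fixed sign, and sends the regular character to $|\sG(\ff)|_{p'}$ times
the characteristic function of the unipotent set
\cite[Chapters~8--9]{DM}. Consequently
\[
 \sum_{u\in\sG(\ff)\ \text{unipotent}}\chi(u)=\pm|\sG(\ff)|_p\,\chi(1).
\]
The same formula holds for $\rho$ on $\sH^\circ(\ff)$. Since $\chi$ is
induced from $\rho$, the left side also equals
\[
 [\sG(\ff):\sH(\ff)]\sum_{u\in\sH(\ff)\ \text{unipotent}}\tr\rho(u)
 =\pm|\sH^\circ(\ff)|_p\,\chi(1).
\]
So $\sH^\circ$ and $\sG$ have the same number of roots. They share a
maximal torus and are therefore equal.
\end{proof}

\part{Supercuspidal blocks}

\section{Tame types and cancellation}\label{sec:tame}
From now on $G$ splits over a tame extension, $p\geq5$ and $p\nmid|W|$.
Let $\cO$ be the ring of integers of $F$, let $\varpi$ be a
uniformizer, of valuation one, and let $\breve F$ be the completed
maximal unramified extension. Write $A_G$ for the maximal split central
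torus, $\cB(G)$ for the enlarged building, and $[z]$ for the image of
$z$ in the reduced building of $G$. The building of a tame twisted Levi
subgroup is identified with its image in $\cB(G)$. We use \cite{KP} for
Bruhat--Tits and Moy--Prasad theory.

\subsection{The construction of Yu and Kim--Yu}
Fix a tame twisted Levi sequence $G^0\subset\cdots\subset G^d=G$ and
characters $\phi_i$ of $G^i$. For $i<d$ the character $\phi_i$ is
$G^{i+1}$-generic of depth $r_i$, with $0<r_0<\cdots<r_{d-1}$. Put
$s_i=r_i/2$. The inclusions are strict, except that repetitions are
allowed for the sequence induced on a Levi subgroup. For
$z\in\cB(G^0)$ put, in the notation of \cite{Yu},
\begin{gather*}
 N_z=\prod_{i=0}^{d-1}(G^i,G^{i+1})_{z,(r_i,s_i)},\qquad
 N_z^+=\prod_{i=0}^{d-1}(G^i,G^{i+1})_{z,(r_i,s_i+)},\\
 J_z=G^0_zN_z,\qquad J_z^\circ=G^0_{z,0}N_z,\qquad
 J_z^1=G^0_{z,0+}N_z,\qquad J_z^+=G^0_{z,0+}N_z^+ .
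\end{gather*}
Then $N_z\subset G_{z,s_0}$ and $J_z/J_z^1=G^0_z/G^0_{z,0+}$. Let
$\sG_z$ be the connected reductive quotient of $G^0$ at $z$, so that
$J_z^\circ/J_z^1=\sG_z(\ff)$. We use the following results.

\begin{enumerate}[label=\textup{(Y\arabic*)},leftmargin=*]
\item\label{Y1} \cite[\S\S4, 11]{Yu}. There is a character $\theta_z$
of $J_z^+$, normalized by $J_z$, which equals $\prod\phi_i$ on
$G^0_{z,0+}$. The pairing $\theta_z([\cdot,\cdot])$ on
$\sW_z=J_z^1/J_z^+$ is nondegenerate. There is a representation
$\kappa_z$ of $J_z$, built from the $\phi_i$ and Weil representations,
which is $\theta_z$-isotypic on $J_z^+$ and irreducible on $N_z$. The
irreducible representations of $J_z$ containing $\theta_z$ are the
$\rho\otimes\kappa_z$, with $\rho$ an irreducible representation of
$J_z/J_z^1$. These objects depend only on $[z]$, and they are
$G^0$-equivariant in $z$.
\item\label{Y2} Every element of $G$ intertwining $\theta_z|_{N_z^+}$
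lies in $N_zG^0N_z$. This is \cite[Theorem~9.4]{Yu}, applied to the
factors of $N_z^+$ in descending order as in
\cite[Proposition~4.1]{Yu}.
\item\label{Y3} \cite[\S7]{KY}, \cite{Fin-constr}. Let $z$ be in
general position in its facet of $\cB(G^0)$, and let $L^0$ be a Levi
subgroup of $G^0$ attached to that facet. Let $\sigma$ be an
irreducible representation of $J_z/J_z^1$ which is cuspidal on
$\sG_z(\ff)$. Then the \emph{Kim--Yu type}
$(J_z,\sigma\otimes\kappa_z)$ is a type for a block $[L,\pi_L]_G$,
where $L=Z_G(A_{L^0})$. Here $\pi_L$ is a Yu supercuspidal
representation for the groups $L^i=L\cap G^i$ and the restricted
characters. The group $J^+$ for that datum is $J_z^+\cap L$, with
character $\theta_z$. Every block has a Kim--Yu type
\cite[Theorem~7.12]{Fin-types}.
\end{enumerate}
In \ref{Y3}, general position means outside a locally finite union of
proper affine subspaces. The datum is \emph{cuspidal} if $L=G$. This
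means that $A_{G^0}=A_G$ and that $z$ gives a vertex of the reduced
building of $G^0$. The quadratic twist used in \cite{AFMO,Mis} only
changes $\sigma$ by a character, so it plays no role here.

\subsection{Cancellation}

\begin{lemma}[Intertwiners lie in the initial group]\label{lem:cancel}
Let $z\in\cB(G^0)$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For $i=1,2$ let $H_i$ be an open subgroup of $J_z$ containing
$N_z$, and let $\rho_i$ be an irreducible representation of $H_i/N_z$.
Then $\rho_i\otimes\kappa_z$ is irreducible. If the two representations
$\rho_i\otimes\kappa_z$ occur in one irreducible representation of $G$,
they are intertwined by an element of $G^0$.
\item Let $K$ be a compact open subgroup with $N_z\subset K$ and
$G^0\cap K\subset G^0_z$. For every irreducible representation $\rho$
of $(J_z\cap K)/N_z$, the representation
$\Ind_{J_z\cap K}^K(\rho\otimes\kappa_z)$ is irreducible.
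\end{enumerate}
\end{lemma}
\begin{proof}
Irreducibility in (a) holds because $\kappa_z|_{N_z}$ is irreducible.
Two constituents of one irreducible representation intertwine. Both are
$\theta_z$-isotypic on $N_z^+$, so an intertwining element lies in
$N_zG^0N_z$ by \ref{Y2}. The factors in $N_z$ can be removed. In (b),
an element of $K$ intertwining $\rho\otimes\kappa_z$ lies in
$N_z(G^0\cap K)N_z\subset J_z\cap K$. Apply Mackey's criterion.
\end{proof}

The next lemma is the computation in the proof of
\cite[Theorem~3.1]{Fin-constr}. For $z,z'\in\cB(G^0)$, let $\sV(z,z')$
be the image of $G^0_z\cap G^0_{z',0+}$ in $\sG_z(\ff)$. It is the
unipotent radical of the parabolic subgroup defined by the direction
from $z$ to $z'$.

\begin{lemma}[Change of point]\label{lem:point}
Let $\rho$ be a representation of $J_z/J_z^1$. If $J_z\cap J_{z'}^+$
acts by $\theta_{z'}$ on a nonzero vector of $\rho\otimes\kappa_z$,
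then $\rho^{\sV(z,z')}\ne0$. If $z'$ is close enough to $z$, then
$J_{z'}^+\subset J_z$ and the converse holds.
\end{lemma}
\begin{proof}
Choose an apartment of $\cB(G^0)$ containing $z$ and $z'$. Let $U$ be
the unipotent radical in $G$ defined by $\eta=z'-z$. The sign of $\eta$
on the roots gives $\sW_z=\sW^-\oplus\sW^0\oplus\sW^+$. The pairing is
defined by generic elements, which $G^0$ fixes. So $\sW^+$ is isotropic
and its orthogonal is $\sW^0\oplus\sW^+$. The group $N_z\cap U$ maps
onto $\sW^+$. It lies in $J_{z'}^+$, and $\theta_{z'}$ is trivial on
it. Its invariants in $\kappa_z$ form a nonzero space $Y$, the space of
$\sW^+$-invariants of the Heisenberg representation.

The stabilizer of $\sW^+$ in the symplectic group acts on $Y$ by the
Weil representation of $(\sW^+)^\perp/\sW^+$, twisted by a quadratic
character \cite[Theorem~2.4]{Ger}. The group $\sV(z,z')$ has odd order
and acts trivially on this quotient. Thus $Q=G^0_z\cap G^0_{z',0+}$
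acts on $Y$ by $\prod\phi_i=\theta_{z'}$. A vector as in the statement
therefore lies in $\rho^{\sV(z,z')}\otimes Y$. For $z'$ close to $z$,
the group $J_{z'}^+$ is generated by $J_z^+$, $Q$ and $N_z\cap U$, and
$\theta_{z'}$ extends $\theta_z$. So $J_{z'}^+$ acts by $\theta_{z'}$
on all of $\rho^{\sV(z,z')}\otimes Y$.
\end{proof}

\begin{lemma}[Cuspidal support]\label{lem:support}
Let $\rho$ be an irreducible representation of $J_z/J_z^1$. Then
$\rho\otimes\kappa_z$ contains a Kim--Yu type on a subgroup of $J_z$.
If $\rho$ is not cuspidal on $\sG_z(\ff)$, the block of this type is
not supercuspidal.
\end{lemma}
\begin{proof}
Among the facets of $\cB(G^0)$ with $z$ in their closure, choose one of
maximal dimension whose pro-unipotent radical has nonzero invariants in
$\rho$. Take $z'$ in this facet, close to $z$ and in general position.
Then $J_{z'}\subset J_z$. By Lemma~\ref{lem:point} and \ref{Y1},
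$\rho\otimes\kappa_z$ contains some irreducible
$\sigma'\otimes\kappa_{z'}$. Suppose $\sigma'$ is not cuspidal. The
same lemma shows that $\rho\otimes\kappa_z$ contains $\theta_{z''}$ for
a nearby point $z''$ in a larger facet, and then that
$\rho^{\sV(z,z'')}\ne0$. This contradicts maximality. So \ref{Y3}
applies. If $\rho$ is not cuspidal, the chosen facet is larger than
that of $z$, and the associated Levi subgroup is proper.
\end{proof}

\section{A very regular element in every type}\label{sec:regular}
In this section and the next we fix a cuspidal datum, with point $x$,
type $(J,\lambda)=(J_x,\sigma\otimes\kappa_x)$ and a supercuspidal
representation $\pi$ containing $\lambda$. We omit the subscript $x$
from $N$, $J^\circ$, $J^1$, $J^+$, $\theta$, $\kappa$ and $\sG$. The
stabilizer $G^0_{[x]}$ normalizes $J$ and $\kappa$.

\begin{lemma}[The reduced labels]\label{lem:labels}
Let $\pi'$ be any irreducible supercuspidal representation of $G$. The
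irreducible representations $\sigma'$ of $\sG(\ff)$ for which
$\sigma'\otimes\kappa|_{J^\circ}$ occurs in $\pi'$ are cuspidal, and
they form at most one $G^0_{[x]}$-orbit.
\end{lemma}
\begin{proof}
The $\theta$-isotypic subspace of $\pi'$ is a sum of irreducible
representations $\rho\otimes\kappa$ of $J$. Each $\rho$ is cuspidal by
Lemma~\ref{lem:support}. Two of these, $\rho\otimes\kappa$ and
$\rho'\otimes\kappa$, are intertwined by some $g\in G^0$, by
Lemma~\ref{lem:cancel}. Lemma~\ref{lem:point} gives
$\rho^{\sV(x,gx)}\ne0$, so $\sV(x,gx)=1$. Since $x$ is a vertex for
$G^0$, this forces $g\in G^0_{[x]}$. Hence $\rho\simeq{}^g\rho'$. Now
restrict to $\sG(\ff)$.
\end{proof}

\subsection{The size of the residue field}
Call a quantity \emph{bounded} if it has a bound depending only on
$\dim G$. In a given dimension there are finitely many possibilities
for a root datum, a Levi subsystem, and a finite group of automorphisms
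with an inertia subgroup and a Frobenius element. This has two
consequences.

First, the index $[G^0_{[x]}:Z(G^0)G^0_{x,0}]$ is bounded. Indeed, the
Kottwitz homomorphism embeds $G^0_{[x]}/G^0_{x,0}$ in the
Frobenius-fixed inertia coinvariants of $\pi_1(G^0)$. The image of the
connected center has finite index there, and this index is determined
by the Galois lattices. So the orbits in Lemma~\ref{lem:labels} have
bounded size.

Second, let $S$ be the maximal unramified subtorus of a maximal torus
of $G$, or the split center of a Levi subgroup. Let $\sS$ be its
reduction. Call $s\in\sS(\ff)$ \emph{very regular} if $\gamma(s)\ne1$
for every nonzero weight $\gamma$ of $S$ on $\operatorname{Lie}G$. The
remaining elements are the $\ff$-points of boundedly many
diagonalizable subgroups, each of smaller dimension and with a bounded
component group. A torus of dimension $k$ has between $(q-1)^k$ and
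$(q+1)^k$ points. Hence there is a bounded constant $c$ with
\begin{equation}\label{eq:proportion}
 \#\{s\in\sS(\ff):s\text{ is not very regular}\}\leq(c/q)\,|\sS(\ff)|.
\end{equation}
We take $q_0$ large enough that $q_0/c$ exceeds the bounded numbers of
characters to which Lemma~\ref{lem:few} is applied below. From now
until the end of \S\ref{sec:descent} we assume $q\geq q_0$.

\subsection{The element and its fixed points}

\begin{proposition}[Locating a type]\label{prop:locate}
Let $\fS$ be a set of boundedly many supercuspidal blocks. Let
$(K,\tau)$ be $\fS$-typical, with $K$ any compact open subgroup, and
suppose
\begin{equation}\label{eq:meet}
 \Hom_{J\cap K}(\tau,\lambda)\ne0 .
\end{equation}
Let $\Gamma$ be the image of $J^\circ\cap K$ in $\sG(\ff)$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item The group $\Gamma$ has a nonzero representation whose induction
to $\sG(\ff)$ is cuspidal.
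\item There is an $F$-torus $S\subset G^0$, maximal among the
$\breve F$-split tori of $G^0$, such that $\Gamma$ contains a very
regular element $\bar t$ of its reduction $\sS$. The torus $\sS$ is an
elliptic maximal torus of $\sG$. The maximal torus $T=Z_{G^0}(S)$ is
elliptic in $G$, and $x\in\cB(T)$.
\item After conjugating $(K,\tau)$ by an element of $J^1$, the group
$K$ contains the lift $t\in S(F)$ of $\bar t$ of order prime to $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:meet} there is an irreducible representation $\sigma_1$ of
$\Gamma$ with $\Hom_{J^\circ\cap K}(\tau,\sigma_1\otimes\kappa)\ne0$.
Let $\sigma'$ be any irreducible constituent of
$X=\Ind_\Gamma^{\sG(\ff)}\sigma_1$. It contains $\sigma_1$, so
$\Hom_{J^\circ\cap K}(\tau,\sigma'\otimes\kappa)\ne0$. By
Lemma~\ref{lem:test}, $\sigma'\otimes\kappa$ occurs in a block in
$\fS$. The irreducible representations in one supercuspidal block have
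the same restriction to $J^\circ$. Lemma~\ref{lem:labels} therefore
shows that $X$ is cuspidal, with boundedly many distinct constituents.
This proves (a).

Take $\sS$ and $\Omega$ from Lemma~\ref{lem:finite}(a). Lift $\sS$ to a
maximal $\breve F$-split torus $S$ of $G^0$, defined over $F$, whose
apartment contains $x$. By \eqref{eq:proportion}, $\Omega$ contains a
very regular element $\bar t$. Conjugating $S$ by $G^0_{x,0}$, we may
assume $\bar t\in\Gamma$. The group $G^0$ is quasi-split over
$\breve F$, so $T$ is a maximal torus. It is elliptic because $\sS$ is
elliptic, $x$ is a vertex for $G^0$, and $A_{G^0}=A_G$. This proves
(b).

The kernel of $J^\circ\cap K\to\Gamma$ is a pro-$p$ group, so $\bar t$
has a lift in $J^\circ\cap K$ of order prime to $p$. By
Schur--Zassenhaus this lift is $J^1$-conjugate to $t$. Conjugation by
$J^1$ preserves \eqref{eq:meet} and $\Gamma$.
\end{proof}

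Very regularity gives $Z_G(t)^\circ=Z_G(S)$. The fixed points in
$\cB(G)$ of an element of finite order prime to $p$ form the building
of its connected centralizer \cite[Theorem~1.9]{PY}. Thus
\begin{equation}\label{eq:fixed}
 \cB(G)^t=\cB(Z_G(S)),\qquad
 \cB(G^0)^t=\cB(T)=x+X_*(A_G)\otimes\R .
\end{equation}
If a representation $\tau$ of $K$ occurs in $\pi$, it occurs in
$\cind_J^G\lambda$, of which $\pi$ is a quotient. By Mackey theory,
\eqref{eq:meet} then holds after conjugating $(K,\tau)$.

\begin{corollary}[Relatively unramified cuspidal data]\label{cor:unram}
Suppose the cuspidal datum is relatively unramified, and let $\fS$ be
as in Proposition~\ref{prop:locate}. Let $\tau$ be an $\fS$-typical
representation of $G_y$ which occurs in $\pi$. After conjugation,
$[y]=[x]$ and $\tau\simeq\Ind_J^{G_x}\lambda$.
\end{corollary}
\begin{proof}
Arrange \eqref{eq:meet} and $t\in G_y$. Here $S$ is a maximal
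$\breve F$-split torus of $G$, so $Z_G(S)=T$. By \eqref{eq:fixed},
$[y]=[x]$. Then $J\subset G_x=G_y$, and $\tau$ contains $\lambda$. The
induced representation is irreducible by Lemma~\ref{lem:cancel}(b).
\end{proof}

In particular such a representation $\pi$ has exactly one conjugacy
class of types on maximal compact subgroups.

\section{Ramified data}\label{sec:ramified}
We prove Theorem~\ref{thm:main}(b). Let $G^0\ne G$ and $r_0\geq8$, and
let $\tau$ be a type for $\pi$ on $K=G_y$. Arrange \eqref{eq:meet} and
$t\in K$, with $S$ and $T$ as in Proposition~\ref{prop:locate}. We show
in turn that $K$ contains $N$, $G^0_{x,0+}$ and $G^0_{x,0}$.

\subsection{The graded Lie algebra}
Choose a finite tame extension $E$ of $\breve F$ which splits $G^0$,
with a uniformizer $\varpi_E$ that is a root of $\varpi$. Then $E$
splits $T$ and $G$. Put
\[
 \bar\fg=\Bigl(\bigoplus_{u\in\R}\fg(E)_{x,u}/\fg(E)_{x,u+}\Bigr)
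 \Big/(\varpi_E-1).
\]
Take any $E$-split maximal torus whose apartment contains $x$. A
Chevalley basis for it identifies $\bar\fg$ with the Lie algebra over
$\bar\ff$ having the root datum of $G$. Define
$\bar\ft\subset\bar\fg^0\subset\bar\fg$ in the same way from $T$ and
$G^0$. Then $\bar\ft$ is a Cartan subalgebra, with root spaces
$\bar\fg_\beta$ indexed by the roots of $T$. Tame descent gives
\begin{equation}\label{eq:descent}
 \bar\fg=\bigoplus_{0<u\leq1}\fg_u\otimes_\ff\bar\ff,\qquad
 \fg_u=\fg(F)_{x,u}/\fg(F)_{x,u+}\simeq G_{x,u}/G_{x,u+},
\end{equation}
and similarly for $\bar\fg^0$ and $\bar\ft$.

For $z\in\cB(G)$ and $c\in\R$, let $\Fil_z^c\subset\bar\fg$ be spanned
by the images of all the lattices
$\fg(E)_{x,u}\cap\fg(E)_{z,u+c}$. For a torus whose apartment contains
$x$ and $z$, it is the sum of the weight spaces with
$\gamma(z-x)\geq c$. So it is a filtration of the Lie algebra,
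compatible with \eqref{eq:descent}. The subalgebra $\Fil_z^0$ is
parabolic, with nilradical $\Fil_z^{0+}$. For $0<u\leq1$, the image of
$G_{x,u}\cap G_z$ in $\fg_u$ is $\fg_u\cap\Fil_z^{-u}$.

\begin{proposition}[Perturbation in positive depth]\label{prop:torus}
One has $\bar\ft\subset\Fil_y^{-1}$.
\end{proposition}
\begin{proof}
Fix $0<u\leq1$ and put $J_u=G^0_{x,u}N$. Since $u<s_0$, the map
$J_u\to\fg_u$ kills $N$ and has image $\fg^0_u$. Let $\mathfrak h$ be
the image of $J_u\cap K$. It suffices to show that
$\ft_u\subset\mathfrak h$.

The element $t$ has order prime to $p$, preserves $\mathfrak h$, and
has fixed space $\ft_u$ in $\fg^0_u$. Suppose that
$\ft_u\not\subset\mathfrak h$. Then there is a nontrivial character
$\chi$ of $\fg^0_u$ which is trivial on $\mathfrak h$ and on
$(1-t)\fg^0_u$. View $\chi$ as a character of $J_u$. The restriction of
$\lambda$ to $J_u$ is a multiple of $\kappa$, and $\chi$ is trivial on
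$J_u\cap K$. Hence $\Hom_{J_u\cap K}(\tau,\chi\otimes\kappa)\ne0$. By
Lemma~\ref{lem:test}, $\chi\otimes\kappa$ occurs in $\pi$. By
Lemma~\ref{lem:cancel}, some $g\in G^0$ intertwines it with $\lambda$.
On $G^0_{x,u}\cap G^0_{gx,0+}$ the two representations act by the
scalars $\chi\prod\phi_i$ and $\prod\phi_i$. So $\chi$ is trivial on
this group, whose image contains $\fg^0_u\cap\Fil^0_{gx}$.

Write $\chi$ as a fixed nontrivial character of $\ff$ composed with a
linear form on $\fg^0_u$. Extend this form to $\bar\fg^0$ by zero on
the other summands of \eqref{eq:descent}. It is nonzero, it kills the
root spaces of $\bar\ft$, and it kills the parabolic subalgebra
$\bar\fg^0\cap\Fil^0_{gx}$. As $p\nmid|W|$, the algebra $\bar\fg^0$ has
a nondegenerate invariant bilinear form. Our linear form then
corresponds to a nonzero element of $\bar\ft$ lying in a nilradical.
This is impossible.
\end{proof}

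\begin{lemma}[An absolute bound on the distance]\label{lem:distance}
One has $G_{x,4}\subset K$, and hence $N\subset K$.
\end{lemma}
\begin{proof}
Let $\Psi$ be the set of roots $\beta$ of $T$ with
$\bar\fg_\beta\subset\Fil_y^{0+}$. The points $x$ and $y$ are rational,
so $\Psi$ is Galois stable. Since $p\geq5$, the structure constants of
a Chevalley basis are nonzero in $\bar\ff$, and so $\Psi$ is closed. It
contains no opposite pair, because a coroot element $h_\beta$ is not
nilpotent. Therefore $\Psi$ lies in a positive system. If it were
nonempty, its sum would be a nonzero Galois-invariant character of
$T/Z(G)$. As $T$ is elliptic, $\Psi$ is empty.

Let $D$ be the largest value of $\gamma(y-x)$, for the roots $\gamma$
of a torus whose apartment contains $x$ and $y$. Let $v\in\Fil_y^D$ be
a corresponding root vector. Then $\ad v$ is nonzero and nilpotent, so
$v\notin\bar\ft$. Write $v=v_0+\sum v_\beta$ in the root decomposition
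for $\bar\ft$. Choose $\beta$ of maximal length among the roots with
$v_\beta\ne0$. For every other such root $\beta'$ we have
$\langle\beta',\beta^\vee\rangle\in\{-2,-1,0,1\}$. With
$h=\ad h_\beta$ this gives
\[
 (h+2)(h+1)\,h\,(h-1)\,v=24\,v_\beta .
\]
By Proposition~\ref{prop:torus}, each of the four factors lowers the
filtration by at most one. Thus $v_\beta\in\Fil_y^{D-4}$. Since
$\beta\notin\Psi$, we obtain $D\leq4$.

The roots are stable under negation, so $\gamma(y-x)\geq-4$ for all
$\gamma$. Hence the root subgroups and the toral part which generate
$G_{x,4}$ all fix $y$. Finally $N\subset G_{x,s_0}$ and $s_0\geq4$.
\end{proof}

\subsection{The depth-zero group}

\begin{proposition}[The reduced type]\label{prop:reduced}
The group $H=G^0\cap K$ satisfies $G^0_{x,0+}\subset H\subset G^0_x$.
There is an irreducible constituent $\sigma_0$ of $\sigma|_H$ with
$\tau\simeq\Ind_{J\cap K}^K(\sigma_0\otimes\kappa)$.
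\end{proposition}
\begin{proof}
The subset $\cB(G^0)$ of $\cB(G)$ is closed and convex. Its point $z$
nearest to $y$ is fixed by $H$, and in particular by $t$. So $[z]=[x]$
by \eqref{eq:fixed}, and $H\subset G^0_x$. By Lemma~\ref{lem:distance},
$J\cap K=HN$. By \eqref{eq:meet}, $\tau$ contains
$\sigma_0\otimes\kappa$ for some irreducible
$\sigma_0\subset\sigma|_H$. Lemma~\ref{lem:cancel}(b) gives the formula
for $\tau$. It follows that
\[
 \cind_K^G\tau\simeq\cind_J^G(X\otimes\kappa),\qquad
 X=\Ind_H^{G^0_x}\sigma_0 ,
\]
where $X$ is viewed as a representation of $J/N$.

Let $\rho$ be an irreducible constituent of $X$. Then
$\cind_J^G(\rho\otimes\kappa)$ is a summand of $\cind_K^G\tau$, so
$(J,\rho\otimes\kappa)$ is itself a type for $\pi$. By
Lemma~\ref{lem:cancel}(a) there is $g\in G^0$ such that the pair
$({}^gJ,{}^g(\rho\otimes\kappa))$ satisfies \eqref{eq:meet}. Apply
Proposition~\ref{prop:locate}(b) to this pair. The image of
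$J^\circ\cap{}^gJ$ in $\sG(\ff)$ contains a regular element of an
elliptic torus, so it lies in no proper parabolic $\ff$-subgroup.

On the other hand, $J^\circ\cap{}^gJ$ fixes the segment from $x$ to
$gx$, and $N\subset G_{x,0+}$ fixes a neighbourhood of $x$. If
$[gx]\ne[x]$, the image would lie in the proper parabolic subgroup of
$\sG$ defined by that segment. Hence $g\in G^0_{[x]}$, and
${}^g\rho\simeq\sigma$.

So the normal subgroup $G^0_{x,0+}$ acts trivially on $X$. The kernel
of an induced representation lies in the inducing subgroup. Therefore
$G^0_{x,0+}\subset H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
It remains to show that the image $\Gamma$ of $G^0_{x,0}\cap K$ is all
of $\sG(\ff)$. Let $\mathcal G$ be the parahoric group scheme of $G^0$
at $x$. Choose $n$ so large that the $n$th congruence subgroup of
$\mathcal G(\cO_{\breve F})$ fixes $y$. The Greenberg functor makes
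$\mathcal G(\cO_{\breve F}/\varpi^n)$ an algebraic group over $\ff$,
which maps onto $\sG$ with unipotent kernel. Let $\mathbf H$ be the
stabilizer of $y$ in this group. It is closed, since it is the
stabilizer of the lattices $\fg(\breve F)_{y,r}$, and it is Frobenius
stable. The image of $\mathbf H(\ff)$ in $\sG(\ff)$ is $\Gamma$.

Let $\sH$ be the image of $\mathbf H$ in $\sG$. By \eqref{eq:fixed},
$y\in\cB(Z_G(S))$. So the bounded subgroup of $S(\breve F)$ fixes $y$,
and $\sS\subset\sH$. Proposition~\ref{prop:locate}(a) and
Lemma~\ref{lem:finite}(b) give $\sH=\sG$.

Thus $\mathbf H^\circ\to\sG$ is surjective, with unipotent kernel
$\mathbf U$. The group $\mathbf U/\mathbf U^\circ$ is a finite normal
$p$-subgroup of the connected reductive group
$\mathbf H^\circ/\mathbf U^\circ$, so it is trivial. By Lang's theorem
$\mathbf H^\circ(\ff)\to\sG(\ff)$ is surjective. Hence
$\Gamma=\sG(\ff)$. With Proposition~\ref{prop:reduced} this proves
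$J^\circ\subset K$ and the formula for $\tau$.
\end{proof}

\part{General blocks and the failure of unicity}

\section{Descent to the supporting Levi}\label{sec:descent}
Let $\fs=[L,\pi_L]_G$ have a relatively unramified Kim--Yu datum with
point $x$, as in \ref{Y3}. The cuspidal datum of $\pi_L$ is then
relatively unramified too, since a Levi subgroup has the same
$\breve F$-rank as the ambient group. Let $P=LU$ be a parabolic
subgroup. Let $\fS$ be the set of $N_G(L)$-conjugates of the block
$[L,\pi_L]_L$. It has at most $|W|$ elements.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
The supercuspidal case is Corollary~\ref{cor:unram}. In general we
first place the point $y$, and then recover the character $\theta_y$.

The representation $\tau$ occurs in an irreducible representation in
$\fs$, hence in the parabolic induction of $\pi_L$. After conjugation,
Mackey theory gives $\Hom_{K\cap P}(\tau,\pi_L)\ne0$. Since
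$\cB(G)=U\cdot\cB(L)$, we may also assume $y\in\cB(L)$. Then
$K\cap P=L_yU_y$, where $U_y=U\cap K$. So the representation
$\tau^{U_y}$ of $L_y$ has an irreducible constituent $\tau_L$ which
occurs in $\pi_L$.

Every irreducible constituent of $\tau^{U_y}$ is $\fS$-typical. Indeed,
if it occurs in an irreducible representation $\pi'$ of $L$, then
$\tau$ occurs in the parabolic induction of $\pi'$. So the inertial
class of $\pi'$ maps to $\fs$, which means that it belongs to $\fS$.
Apply Corollary~\ref{cor:unram} to $L$ and $\tau_L$. After conjugating
by $L$, we have
\[
 y\in x+X_*(A_L)\otimes\R\subset\cB(G^0),
\]
and $\tau_L$ contains the character $\theta_y$ of $Q=J_y^+\cap L$.

Identify the reduction of $A_L$ with the group of elements of $A_L$ of
finite order prime to $p$. Let $a$ be a very regular element of this
group. It normalizes the two pro-$p$ groups $QU_y$ and $J_y^+$. Both
have centralizer $Q$ for $a$; for $J_y^+$ this follows from its Iwahori
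decomposition. Extend $\theta_y|_Q$ to $QU_y$ trivially on $U_y$.
Applying Lemma~\ref{lem:coprime} to both groups gives
\begin{equation}\label{eq:two-traces}
 \tr\bigl(a\mid\tau^{J_y^+,\theta_y}\bigr)
 =\tr\bigl(a\mid\tau^{Q,\theta_y}\bigr)
 =\tr\bigl(a\mid(\tau^{U_y})^{Q,\theta_y}\bigr).
\end{equation}
The last space is nonzero. The reduction of $A_L$ acts on it through
central characters of the blocks in $\fS$. So the last trace, as a
function of $a$, is a nonzero combination of at most $|W|$ characters.
By Lemma~\ref{lem:few} and \eqref{eq:proportion} it is nonzero at some
very regular $a$. Then \eqref{eq:two-traces} shows that $\tau$ contains
the character $\theta_y$ of $J_y^+$.

Now $J_y\subset K$, and by \ref{Y1} the representation $\tau$ contains
some irreducible $\rho\otimes\kappa_y$. Since $G^0\cap K=G^0_y$,
Lemma~\ref{lem:cancel}(b) gives
$\tau\simeq\Ind_{J_y}^K(\rho\otimes\kappa_y)$. By
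Lemma~\ref{lem:support}, $\tau$ contains a Kim--Yu type on a subgroup
of $K$. The block of that type is $\fs$, because $\tau$ occurs in an
irreducible representation in $\fs$.
\end{proof}

\section{\texorpdfstring{An additional type for $G_2$}{An additional type for G2}}
\label{sec:G2}
Let $G$ be split of type $G_2$. In this section we assume only that
$p\geq5$. Let $\alpha$ and $\beta$ be the long and the short simple
root, and let $\delta=2\alpha+3\beta$ be the highest root. Fix a
Chevalley basis $(e_\gamma)$ and the corresponding origin of the
standard apartment. The grading of order three used below is one of the
stable gradings of Reeder--Yu \cite{RY}. We verify the properties we
need.

\subsection{Two points of the apartment}
Define $x$ and $y$ by
\[
 \alpha(x)=\tfrac13,\quad\beta(x)=0,\qquad\qquad
 \alpha(y)=-\tfrac12,\quad\beta(y)=\tfrac12 .
\]
The roots $\alpha+\beta$ and $\alpha+3\beta$ are integral at $y$. So
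$y$ is a vertex, and $K=G_y$ is a maximal compact subgroup. The affine
roots whose value at $x$ lies in $(0,1]$ are listed below, with
$0\leq j\leq3$.
\begin{center}
\begin{tabular}{lccccc}
\toprule
affine root & $\alpha+j\beta$ & $1-\delta$ & $\delta$
 & $1-\alpha-j\beta$ & $1\pm\beta$\\
\midrule
value at $x$ & $1/3$ & $1/3$ & $2/3$ & $2/3$ & $1$\\
value at $y$ & $(j-1)/2$ & $1/2$ & $1/2$ & $(3-j)/2$ & $1\pm1/2$\\
\bottomrule
\end{tabular}
\end{center}
Thus $\alpha$ is the only affine root which is positive at $x$ and
negative at $y$. In particular $G_{x,2/3}\subset K$. The quotient
$\sV=G_{x,1/3}/G_{x,2/3}$ is the $\ff$-space with basis
$e_{\alpha+j\beta}$, $0\leq j\leq 3$, and $\varpi e_{-\delta}$. Let
$\sV'$ be the hyperplane spanned by the four basis vectors other than
$e_\alpha$. Then
\begin{equation}\label{eq:hyperplane}
 G_{x,1/3}\cap K\ \text{is the inverse image of }\sV'
 \text{ in }G_{x,1/3}.
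\end{equation}
The group $G_x/G_{x,1/3}$ is $\GL_2(\ff)$, with roots $\pm\beta$. It
acts on $\varpi e_{-\delta}$ by $\det^{-1}$. It acts on the span of the
$e_{\alpha+j\beta}$ as on binary cubic forms, by
$\operatorname{Sym}^3\otimes\det^{-1}$. A cubic form with zero
$e_\alpha$-coefficient is one that vanishes at a certain fixed rational
point of the projective line.

\subsection{The torus and the Yu datum}
Choose $a_1,a_2,a_3\in\cO$ so that the reduction of
$\sum_{j=1}^3a_je_{\alpha+j\beta}$ is the product of a linear form and
an irreducible quadratic form. Put
\[
 Y=\varpi e_{-\delta}+\sum_{j=1}^3a_je_{\alpha+j\beta},\qquad
 Y_0=e_{-\delta}+\sum_{j=1}^3a_je_{\alpha+j\beta}.
\]
The image $\bar Y$ of $Y$ in $\sV$ lies in $\sV'$.

\begin{lemma}[The inducing torus]\label{lem:G2torus}
The centralizer $T$ of $Y$ is a tame anisotropic maximal torus with
$x\in\cB(T)$. Every root of $T$ takes a value of valuation $1/3$ on
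$Y$. Moreover $T(F)\subset G_{x,1/3}$, and the image of $T(F)$ in $\sV$
is $\ff\bar Y$.
\end{lemma}
\begin{proof}
Let $\mu$ be the cocharacter with $\langle\alpha,\mu\rangle=1$ and
$\langle\beta,\mu\rangle=0$. Then
\[
 Y=\varpi^{1/3}\Ad\bigl(\mu(\varpi^{-1/3})\bigr)Y_0,
\]
and $\mu(\varpi^{-1/3})$ carries the origin to $x$. Grade $\fg(\ff)$ by
$\mu$ modulo $3$. The piece of degree $k$ is identified with
$\fg_{x,k/3}/\fg_{x,k/3+}$.

Over $\bar\ff$, the group $\GL_2$ is transitive on the cubic forms with
distinct roots. So the reduction of $Y_0$ is conjugate under $\GL_2$ to
$C=c\,e_{-\delta}+e_\alpha+e_{\alpha+3\beta}$, with $c\ne0$. This is a
weighted cyclic permutation matrix in the subalgebra $\mathfrak{sl}_3$
spanned by the long roots. Its three eigenvalues $\xi_i$ are distinct
and nonzero. The roots of $G_2$ take the values $\pm\xi_i$ and
$\xi_i-\xi_j$ on it, so $C$ is regular semisimple in $\fg(\bar\ff)$.
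Its centralizer is spanned by the matrices $C$ and $C^2$, which have
degrees $1$ and $2$.

It follows that $Y_0$ is regular semisimple with unit root values. Its
centralizer is an unramified maximal torus whose building contains the
origin. This proves the assertions on tameness, on $x$ and on the root
values. The graded pieces of $\ft$ have no part of degree $0$, so $T$
is anisotropic. Their part of degree $1$ is $\ff\bar Y$.

Thus $T(F)$ fixes $x$, and its image in $\GL_2(\ff)$ fixes $\bar Y$.
Let $g\in\GL_2(\ff)$ fix $\bar Y$. Then $\det g=1$, and $g$ fixes the
unique rational root of the cubic. If $g$ fixes the other two roots it
is scalar. A scalar acts on the cubic by that same scalar, so $g=1$. If
$g$ exchanges the two roots, the preceding case gives $g^2=1$. A
nonscalar involution has determinant $-1$, which is excluded. Hence
$T(F)\subset G_{x,1/3}$, and so $T(F)=T(F)_{1/3}$ has image
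$\ff\bar Y$.
\end{proof}

Let $B$ be the Killing form, which is perfect on $\fg(\cO)$. Let $\psi$
be a character of $F$ which is trivial on $\varpi\cO$ and nontrivial on
$\cO$. Choose a character $\phi$ of $T(F)$ whose restriction to
$T(F)_{2/3}$ is given, through the Moy--Prasad isomorphism, by
$Z\mapsto\psi(B(\varpi^{-1}Y,Z))$. By Lemma~\ref{lem:G2torus}, $\phi$
is $G$-generic of depth $2/3$. The tower $T\subset G$, the point $x$
and the character $\phi$ form a cuspidal Yu datum, with
\[
 J=J^\circ=T(F)G_{x,1/3}=G_{x,1/3},\qquad J^+=T(F)G_{x,2/3}.
\]
The quotient $\sW=J/J^+=\sV/\ff\bar Y$ has dimension four over $\ff$.
The pairing $\theta([\cdot,\cdot])$ on $\sW$ is $\psi$ composed with
the $\ff$-bilinear symplectic form $B(\varpi^{-1}Y,[\cdot,\cdot])$. The
representation $\lambda$ is the unique irreducible representation of
$J$ containing $\theta$, and it has dimension $q^2$. The representation
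$\pi=\cind_J^G\lambda$ is irreducible and supercuspidal, of depth $2/3$
\cite{Yu,Fin-constr}.

\subsection{The new type}

\begin{theorem}[Failure of unicity]\label{thm:G2}
There is an irreducible representation $\tau$ of $K=G_y$ with
$\cind_K^G\tau\simeq\pi$. It is a type for $\pi$. It is not induced
from any Yu type for $\pi$ defined on a subgroup of $K$.
\end{theorem}
\begin{proof}
Put $H=J\cap K$. Since $\bar Y\in\sV'$, Lemma~\ref{lem:G2torus} and
\eqref{eq:hyperplane} show that $H$ contains $J^+$, and that $H/J^+$ is
the hyperplane $\sV'/\ff\bar Y$ of $\sW$. A hyperplane in a symplectic
space contains its orthogonal, and so it contains a Lagrangian
subspace. The character $\theta$ extends to the inverse image of this
Lagrangian, and any extension induces to $\lambda$. By induction in
stages, $\lambda\simeq\Ind_H^J\lambda_H$ for a representation
$\lambda_H$ of $H$.

Put $\tau=\Ind_H^K\lambda_H$. Then
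\[
 \cind_K^G\tau\simeq\cind_H^G\lambda_H\simeq\cind_J^G\lambda=\pi .
\]
As $\pi$ is irreducible, so is $\tau$. By Frobenius reciprocity $\pi$
is the only irreducible representation containing $\tau$, and $\tau$
occurs in $\pi$ exactly once.

Consider the Mackey decomposition
\[
 \pi|_K\simeq\bigoplus_{g\in K\backslash G/J}
 \Ind_{K\cap{}^gJ}^K{}^g\lambda .
\]
The summand for $g=1$ contains $\tau$, because
$\lambda_H\subset\lambda|_H$. Suppose that ${}^gJ\subset K$ and
$\tau\simeq\Ind_{{}^gJ}^K{}^g\lambda$. Then $\tau$ also occurs in the
summand for $g$. Multiplicity one forces $g\in KJ$, and hence
$J\subset K$. But $[J:J\cap K]=q$ by \eqref{eq:hyperplane}. So no such
$g$ exists.

Finally, two Yu data for the same supercuspidal representation give
conjugate inducing pairs \cite[\S6]{HM}. Every Yu type for $\pi$ is
therefore a conjugate of $(J,\lambda)$.
\end{proof}

\begin{remark}[Where the reduction stops]
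In this example $K$ contains the whole initial group $G^0=T$ and the
whole of $J^+$. No perturbation of the character $\phi$ can therefore
distinguish $K$ from a group containing $J$. What $K$ misses is one
line in the Heisenberg layer, and $\lambda$ can be built without that
line. The hypothesis $r_0\geq8$ in Theorem~\ref{thm:main}(b) excludes
this by placing the layer inside $G_{x,4}$.
\end{remark}

\end{document}
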